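\documentclass{article}
\usepackage{amssymb,amsmath,amsthm}
\newtheorem{proposition}{Proposition}[section]
\newtheorem{lemma}[proposition]{Lemma}
\newtheorem{theorem}{Theorem}
\newtheorem{definition}{Definition}
\newtheorem*{thm}{Theorem}
\theoremstyle{definition}
\newtheorem{paragr}{}[section]
\newcommand{\cA}{\mathcal A}
\newcommand{\cB}{\mathcal B}
\newcommand{\cD}{\mathcal D}
\newcommand{\cG}{\mathcal G}
\newcommand{\cW}{\mathcal W}
\newcommand{\E}{\mathbb E}
\newcommand{\Z}{\mathbb Z}
\newcommand{\hK}{\widehat K}
\DeclareMathOperator{\cl}{cl}
\DeclareMathOperator{\diag}{diag}

\begin{document}

\title{Two-Fold Simple Actions of Abelian Groups\\ and Countable Fields}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove that a weakly mixing two-fold simple action of a countable abelian group is simple of all orders, unless its quotient by a compact group is a finite quotient of the dual of a countable field, acted on by multiplications. No exception occurs for a finitely generated group. In particular, for $\Z^d$-actions two-fold simplicity implies simplicity, and two-fold minimal self-joinings imply minimal self-joinings of all orders. We determine exactly the countable abelian groups for which the latter implication fails. We also show that Kalikow's theorem on rank one mixing fails for some torsion abelian groups, and describe the counterexamples.
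\end{abstract}

\section{Introduction}

\begin{paragr}\textbf{Background.}
An action has minimal self-joinings when its copies can be coupled invariantly only in the obvious ways. Rudolph \cite{Ru} introduced this property and found it in a rank one mixing transformation. Veech \cite{Ve} and del Junco and Rudolph \cite{JR} studied the wider notion of simplicity, in which graphs of arbitrary commuting automorphisms also count as obvious. Both properties have a version for each number of copies. A question going back to \cite{JR} asks whether the version for two copies implies all the others. It is the counterpart for joinings of Rokhlin's problem on multiple mixing. See \cite{Gl} for the general theory, and \cite[Q12]{Ry24} and \cite{Ry26} for recent accounts of the question.
\end{paragr}

\begin{paragr}\textbf{History.}
For a single transformation, King \cite{Ki} showed that four copies suffice, and Glasner, Host and Rudolph \cite{GHR} reduced this to three. Two suffice when the spectrum is singular, by Host's theorem \cite{Ho}. Ryzhikov obtained positive answers for flows, and for minimal self-joinings of $\Z^d$-actions that have finite rank or are mixing of order three. He also found counterexamples for noncommutative groups; see \cite{Ry97,Ry24,Ry26}.

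Kalikow \cite{Ka} proved that mixing rank one transformations are mixing of order three, and Rokhlin's problem for one transformation was recently settled in full \cite{Op}. Together with \cite{GHR} and \cite{Ry97}, this answers the question for minimal self-joinings of $\Z$-actions. That argument is unavailable for $\Z^2$, where Ledrappier \cite{Le} showed that mixing does not imply multiple mixing.
\end{paragr}

\begin{paragr}\textbf{Result.}
We answer the question for all countable abelian groups. If $K$ is a countably infinite field, its multiplicative group acts on the compact dual $\hK$ of its additive group. This action has minimal self-joinings of order two but not of order three. Our main result (Theorem~\ref{T:main}) says that every weakly mixing abelian counterexample, for simplicity as well as for minimal self-joinings, comes from a field in this way.

We show that probabilistic dependence among copies of a two-fold simple system is a closure operation with the exchange property. Over one fixed copy it defines a projective space. The centralizer of the system acts on this space by diagonal matrices, and their entries, together with zero, turn out to be closed under addition. This produces the field, and Bochner's theorem then produces a joining with its dual. The pattern of the argument comes from the work of Zilber and Hrushovski on locally modular geometries in model theory \cite{Hr,Pi}, although we use no theorem of model theory. We do not use \cite{Ho} or \cite{Op}.
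\end{paragr}

\begin{paragr}\textbf{Applications.}
Since an infinite field is not finitely generated as a ring, the answer is affirmative for every $\Z^d$ (Theorem~\ref{T:fg}). Theorem~\ref{T:groups} lists the abelian groups for which the answer for minimal self-joinings is negative. We conclude with rank one actions of torsion abelian groups. For direct sums of finite groups, Danilenko \cite{Da} constructed such actions that are mixing of all orders. We show that a mixing rank one action of a direct sum of finite cyclic groups need not be mixing of order three, and that all such failures come from algebraic extensions of finite fields (Theorem~\ref{T:rank}).
\end{paragr}

\section{Preliminaries}\label{S:prelim}

\begin{paragr}\textbf{Systems and Joinings.}
A \textbf{system} is a measure-preserving action of a countable group $\Gamma$ on a standard probability space. Commutativity of $\Gamma$ is not needed until Section~\ref{S:main}. Factors are identified with invariant $\sigma$-algebras, modulo null sets. An \textbf{automorphism} of a system is required to commute with the action. The automorphisms of $X$ form its \textbf{centralizer} $C(X)$, which carries the weak topology.

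Suppose that an isomorphism is given between factors of two ergodic systems. Almost every ergodic component of the relatively independent joining is an ergodic joining that identifies these factors. We call any such ergodic joining an \textbf{amalgam}.
\end{paragr}

\begin{paragr}\textbf{Simplicity.}
Let $(X,\mu)$ be a weakly mixing system, which we always assume is not a single point. It is \textbf{$2$-simple} when each ergodic joining of $X$ with itself is $\mu\times\mu$ or is carried by the graph of an element of $C(X)$. It is \textbf{$n$-simple} when, in addition, every pairwise independent ergodic joining of at most $n$ copies of $X$ is the product measure. It is \textbf{simple} when this holds for all $n$. If $C(X)$ is just the image of $\Gamma$, these properties are called \textbf{minimal self-joinings} of order two, of order $n$, and of all orders.

\begin{thm}[Veech \cite{Ve}, del Junco--Rudolph \cite{JR}]
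Let $X$ be $2$-simple. Every nontrivial factor of $X$ is the algebra $X/L$ of $L$-invariant sets, where $L$ is its pointwise stabilizer in $C(X)$, and $L$ is compact. If $L$ is a compact normal subgroup of $C(X)$, then $X/L$ is $2$-simple with centralizer $C(X)/L$.
\end{thm}

An action of an abelian group is \textbf{mixing of order $k$} when
\[
\mu(\gamma_1A_1\cap\dots\cap\gamma_kA_k)\to\mu(A_1)\cdots\mu(A_k)
\]
as all $\gamma_i^{-1}\gamma_j$, $i\ne j$, leave finite sets. A mixing simple action is mixing of all orders. Indeed, any limit of the left side defines a pairwise independent self-joining. Its ergodic components are pairwise independent because $\mu\times\mu$ is ergodic, so they are all the product measure.
\end{paragr}

\begin{paragr}\textbf{Distal Closure.}
We use the following facts from the Furstenberg--Zimmer theory \cite{Fu,Zi}; see also \cite[Chapters 9 and 10]{Gl}. Let $\cA$ be a factor of an ergodic system $\Omega$.
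\begin{itemize}
\item[(D1)] There is a largest factor $\overline{\cA}$ of $\Omega$ that is a distal extension of $\cA$. The operation $\cA\mapsto\overline{\cA}$ is monotone and idempotent. Every factor containing $\overline{\cA}$ is relatively weakly mixing over $\overline{\cA}$. Finite-to-one extensions are distal.
\item[(D2)] Inside $\Omega$, a distal extension of $\cA$ and a relatively weakly mixing extension of $\cA$ are relatively independent over $\cA$.
\item[(D3)] The relative product over $\cA$ of a relatively weakly mixing extension with an ergodic extension $\cB$ is ergodic, and is relatively weakly mixing over $\cB$.
\end{itemize}
The last two facts imply a fourth.
\begin{itemize}
\item[(D4)] A weakly mixing factor independent of $\cA$ is independent of $\overline{\cA}$.
\end{itemize}
\end{paragr}

\section{Dependence among Copies}\label{S:dep}

\begin{paragr}\textbf{Basic Notions.}
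In this section and the next, $X$ is a weakly mixing $2$-simple system and $C=C(X)$.

\begin{definition}
A \textbf{\emph{copy}} of $X$ in an ergodic system $\Omega$ is a factor map $x\colon\Omega\to X$. For a set $A$ of copies, let $\sigma(A)$ be the factor they generate. The \textbf{\emph{closure}} $\cl(A)$ is the set of copies measurable with respect to $\overline{\sigma(A)}$.
\end{definition}

We regard copies as random variables. The group $C$ acts on them by $cx=c\circ x$, and an automorphism $g$ of $\Omega$ acts by $gx=x\circ g^{-1}$. These two actions commute.

\begin{lemma}\label{L:dich}
Let $x$ be a copy and $\cA$ a factor in an ergodic system $\Omega$. If $x$ is not independent of $\cA$, then $x$ is $\overline{\cA}$-measurable. If moreover $C$ is countable, then the conditional law of $x$ given $\cA$ almost surely has finite support.
\end{lemma}

\begin{proof}
Put $Jf=\E[f(x)\mid\overline{\cA}]$ for $f\in L^2(X)$. The relative square of $\Omega$ over $\overline{\cA}$ is ergodic. The two versions of $x$ in it therefore form an ergodic self-joining of $X$, whose Markov operator is $J^*J$. This is not the product joining, since $Jf\ne0$ for some $f$ of mean zero. So it is a graph and $J^*J$ is unitary. Hence $J$ is isometric, which means that $x$ is $\overline{\cA}$-measurable.

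For the same reason, the two versions of $x$ in the relative square over $\cA$ are not independent. If $C$ is countable, their joint law charges a graph. Thus the conditional law of $x$ given $\cA$ has an atom with positive probability. The conditional mass of the value taken by $x$ is an invariant function on $\Omega$, so it is a positive constant.
\end{proof}

By Lemma~\ref{L:dich} and (D4),
\begin{equation}\label{E:cl}
x\in\cl(A)\quad\Longleftrightarrow\quad x\text{ is not independent of }\sigma(A).
\end{equation}
The operation $\cl$ is monotone and idempotent by (D1). By \eqref{E:cl}, every element of $\cl(A)$ lies in the closure of a finite subset of $A$. The exchange property also holds: if $x\notin\cl(A)$ and $y\notin\cl(A,x)$, then $\sigma(A)$, $x$ and $y$ are jointly independent, so $x\notin\cl(A,y)$.

Thus $\cl$ is a pregeometry, or finitary matroid, and we may speak of \textbf{bases} and \textbf{rank}. Its independent sets are exactly the jointly independent families of copies. By $2$-simplicity, $\cl(x)=Cx$.
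\end{paragr}

\begin{paragr}\textbf{Saturated Systems.}
We need an analogue of an algebraic closure.

\begin{definition}
An ergodic system $\Omega$ is \textbf{\emph{saturated of rank $n$}} when it is generated by its copies, these have rank $n$, and in every ergodic extension of $\Omega$ each copy that is not independent of $\Omega$ is $\Omega$-measurable.
\end{definition}

\begin{proposition}\label{P:sat}
For each $n\ge1$ there is a saturated system of rank $n$. It contains only countably many classes $Cx$.
\end{proposition}

\begin{proof}
Start with $\Omega_0=X^n$. If $\Omega_\alpha$ is not saturated, choose an ergodic extension and a copy $z_\alpha$ witnessing this, and let $\Omega_{\alpha+1}$ be generated by $\Omega_\alpha$ and $z_\alpha$. At countable limit ordinals take inverse limits. By Lemma~\ref{L:dich}, each $\Omega_\alpha$ is distal over $\Omega_0$, so it has rank $n$. By (D4), no $z_\alpha$ is independent of $\Omega_0$.

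The classes $Cz_\alpha$ are distinct, so the $z_\alpha$ are pairwise independent. For $\varphi\in L^2(\Omega_0)$ of mean zero, Bessel's inequality gives
\[
\sum_\alpha\big\|\E[\varphi\mid z_\alpha]\big\|_2^2\le\|\varphi\|_2^2 .
\]
Each $\alpha$ contributes a positive term for some $\varphi$ in a fixed countable dense set. Hence the construction stops at a countable ordinal. The same inequality shows that there are only countably many classes.
\end{proof}

\begin{lemma}\label{L:ext}
Let $\Omega$ be saturated. An isomorphism between two factors of $\Omega$, each of which contains a basis, extends to an automorphism of $\Omega$.
\end{lemma}

\begin{proof}
Take an amalgam of $\Omega$ with itself over the isomorphism. Every copy in the second coordinate depends on a basis that is measurable in the first coordinate. By saturation it is itself measurable in the first coordinate. The same holds with the coordinates exchanged. Since the copies generate $\Omega$, the amalgam is the graph of an automorphism.
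\end{proof}

\begin{lemma}\label{L:indep}
Let $B,A_1,A_2$ be disjoint finite sets of copies whose union is independent. Then $\cA_1=\overline{\sigma(B\cup A_1)}$ and $\cA_2=\overline{\sigma(B\cup A_2)}$ are relatively independent over $\cD=\overline{\sigma(B)}$.
\end{lemma}

\begin{proof}
By (D4), $\sigma(A_2)$ is independent of $\cA_1$. So $\cA_1$ and $\cB=\cD\vee\sigma(A_2)$ are relatively independent over $\cD$. By (D1) and (D3), $\cA_1\vee\cB$ is relatively weakly mixing over $\cB$. By (D2) it is relatively independent of $\overline{\cB}=\cA_2$ over $\cB$. Therefore $\E[\varphi\mid\cA_2]=\E[\varphi\mid\cB]=\E[\varphi\mid\cD]$ for $\varphi\in L^2(\cA_1)$.
\end{proof}
\end{paragr}

\section{The Projective Space of Copies}\label{S:proj}

\begin{paragr}\textbf{Intersections.}
Let $\Omega$ be saturated of rank $n$ and fix a copy $b$ in $\Omega$. The next proposition is the key geometric step. Its probabilistic input is the observation behind King's theorem \cite{Ki}, that $J^*J=0$ forces $J=0$. The rest follows the proof that a linear strongly minimal set is locally modular (see \cite{Pi}).

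\begin{proposition}\label{P:mod}
Let $A$ be a set of copies containing $b$. Let $y\notin\cl(A)$ and $z\in\cl(A,y)$, and suppose that $b,y,z$ are independent. Then there is a copy
\[
w\in\cl(A)\cap\cl(b,y,z)\quad\text{with}\quad w\notin\cl(b).
\]
\end{proposition}

\begin{proof}
Put $\cB=\overline{\sigma(A)}$. The copy $y$ is independent of $\cB$. The pair $(y,z)$ is not, since $z$ is independent of $y$ but lies in $\cl(A,y)$. Let $\cW\subset\cB$ be the factor generated by the functions $\E[\varphi(y,z)\mid\cB]$, with $\varphi$ bounded. Then $(y,z)$ is not independent of $\cW$ either.

We claim that if $t$ is a tuple of copies in $\Omega$ such that $(y,z,t)$ is an independent family, then $t$ is independent of $\cW$.

To see this, form the relative product over $\cB$ of versions of $\Omega$ indexed by $i\ge0$. It is ergodic by (D1) and (D3). Identify $\Omega$ with coordinate $0$, and write $y_i,z_i$ for the versions of $y,z$. The copies $y_1,y_2,\dots$ are independent, and jointly independent of $\Omega$. For a suitable $\varphi$ of mean zero and every $i\ge1$,
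\[
\E\big[\varphi(y,z)\overline{\varphi(y_i,z_i)}\big]
=\big\|\E[\varphi(y,z)\mid\cB]\big\|_2^2>0 .
\]
So $y,z,y_i,z_i$ are dependent, while $y,z,y_i$ are independent. Hence $z_i\in\cl(y,z,y_i)$. By the conditional law of large numbers,
\[
\cW\subset\sigma(y_i,z_i:i\ge1)\subset\overline{\sigma(y,z,y_1,y_2,\dots)},
\]
where the closure is taken in the relative product. The tuple $t$ generates a weakly mixing factor independent of $\sigma(y,z,y_1,y_2,\dots)$, so the claim follows from (D4).

In particular, $b$ is independent of $\cW$. There is thus an isomorphism from $\cW\vee\sigma(y)$ to $\cW\vee\sigma(b)$ that fixes $\cW$ and sends $y$ to $b$. An amalgam of $\Omega$ with itself over this isomorphism is an ergodic extension of $\Omega$. It contains a copy $w$ such that $(\cW,b,w)$ has the same joint law as $(\cW,y,z)$.

Now $b$ and $w$ are independent, and the pair $(b,w)$ is not independent of $\cW$. Since $b$ is independent of $\cW$, the copy $w$ cannot be independent of $\cW\vee\sigma(b)\subset\cB$. By saturation $w$ is a copy in $\Omega$, and $w\in\cl(A)$. By the claim, $y,z,b,w$ are not independent. Therefore $w\in\cl(b,y,z)$.
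\end{proof}
\end{paragr}

\begin{paragr}\textbf{Coordinates.}
Call the sets $[x]=\cl(b,x)$, for $x\notin\cl(b)$, \textbf{points}. The operation $A\mapsto\cl(b,A)$ makes the set $P$ of points into a geometry of rank $n-1$. Its closed subsets of rank two are called \textbf{lines}.

\begin{proposition}\label{P:proj}
Suppose that $n\ge5$ and that some set of distinct points is dependent. Then $P$ is the projective space of a right vector space $V$ of dimension $n-1$ over a countable division ring $D$, and closure is linear span.
\end{proposition}

\begin{proof}
By Proposition~\ref{P:mod}, the closure of a nonempty closed set together with one more point $[y]$ is the union of the lines joining $[y]$ to points of that set. It follows that two lines in a plane meet. It also follows, by induction, that a set of points is closed as soon as it contains the line through any two of its points.

If all lines had two points, every set would be closed, contrary to the hypothesis. By Lemma~\ref{L:ext}, the automorphisms fixing $b$ act transitively on lines, so every line has at least three points. Thus $P$ satisfies the axioms of a projective space, of projective dimension $n-2\ge3$. By the Veblen--Young theorem, such a space comes from a vector space over a division ring \cite[Chapter 3]{BR}. The ring is countable by Proposition~\ref{P:sat}.
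\end{proof}

By the fundamental theorem of projective geometry \cite[Chapter 3]{BR}, each collineation of $P$ is induced by a semilinear map of $V$, unique up to a scalar. Suppose that the collineation fixes every point of a line. On the corresponding two-dimensional subspace, the map is then multiplication by a scalar. After rescaling it is the identity there, and hence is linear. So such a collineation is induced by a unique linear map that is the identity on this subspace.
\end{paragr}

\section{Actions on Duals of Fields}\label{S:fields}

\begin{paragr}\textbf{Construction.}
Let $K$ be a countably infinite division ring. Let $\hK$ be the compact group of additive homomorphisms $\xi\colon K\to\mathbb R/\Z$, with Haar measure. Its characters are $\chi_t(\xi)=e^{2\pi i\xi(t)}$, for $t\in K$. The group $K^\times$ acts on the right by
\[
(\xi s)(t)=\xi(st).
\]
It permutes the nontrivial characters freely and transitively, so every infinite subgroup of $K^\times$ is mixing. Since $s-1$ is invertible for $s\ne1$, the action is free on $\hK\setminus\{0\}$. Such actions are familiar in algebraic dynamics. For the failure of multiple mixing in actions of the multiplicative rationals, see \cite{MW}.
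\end{paragr}

\begin{paragr}\textbf{Self-Joinings.}
The transitivity on characters determines all two-fold self-joinings.

\begin{proposition}\label{P:field}
The $K^\times$-system $\hK$ is $2$-simple with countable centralizer. If $K$ is a field and $F\subset K^\times$ is a finite subgroup, then the action of $K^\times/F$ on $\hK/F$ is mixing and has minimal self-joinings of order two. It is neither $3$-simple nor mixing of order three.
\end{proposition}

\begin{proof}
All nontrivial Fourier coefficients of an invariant probability measure on $\hK$ are equal. So the only ergodic measures are Haar measure and $\delta_0$.

For $a\in K^\times$ put $(a\xi)(t)=\xi(ta)$; this defines an automorphism of the system. Let $(\xi,\xi')$ be distributed according to an ergodic self-joining. For each $a$, the law of $\xi-a\xi'$ is ergodic. If it is $\delta_0$ for some $a$, the joining is a graph. Otherwise $\E[\chi_t(\xi)\overline{\chi_{ta}(\xi')}]=0$ for all $t,a\in K^\times$, and the joining is the product. This proves the first statement. When $K$ is commutative we have $a\xi=\xi a$, which gives minimal self-joinings of order two for $\hK$, and hence for $\hK/F$.

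For independent $\xi$ and $\xi'$, the images in $\hK/F$ of $\xi$, $\xi'$ and $\xi+\xi'$ are pairwise independent. They are not independent, as the first two leave finitely many choices for the third. Finally, $f=\sum_{a\in F}\chi_a$ is $F$-invariant and has mean zero, while for $t\ne0,-1$,
\[
\int f(\xi)f(\xi t)\overline{f(\xi(1+t))}\,d\xi
=\#\{(a,a',a'')\in F^3:a+ta'=(1+t)a''\}\ge1 .
\]
As $t$ leaves finite sets, so do $1+t$ and $(1+t)/t$. Thus mixing of order three fails.
\end{proof}
\end{paragr}

\section{Two-Fold Simple Actions of Abelian Groups}\label{S:main}

\begin{paragr}\textbf{A Linear Representation.}
Throughout this section $\Gamma$ is abelian, and $X$ is a weakly mixing $\Gamma$-system that is $2$-simple but not simple. The image of $\Gamma$ is then a central subgroup of $C=C(X)$.

Some ergodic self-joining of $X$ consists of copies $x_1,\dots,x_m,z$, with $m\ge2$, that are dependent while every proper subfamily is independent. Let $\Omega$ be saturated of rank $m+3$, with basis $x_1,\dots,x_m,p,q,b$. By amalgamating over $x_1,\dots,x_m$ and using saturation, we may take $z$ to be a copy in $\Omega$. Put
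\[
M=\cl(x_1,\dots,x_m),\qquad \cD=\overline{\sigma(p,q,b)}.
\]
Since $b\notin M$, a family of copies in $M$ is independent exactly when the corresponding family of points of $P$ is. In particular, for $u,u'\in M$ we have $[u]=[u']$ exactly when $u'\in Cu$. The points $[x_1],\dots,[x_m],[z]$ are distinct and dependent, so Proposition~\ref{P:proj} applies. Let $E\subset V$ be the span of $[x_1],\dots,[x_m]$.

Let $\cG$ be the group of automorphisms of $\Omega$ that are the identity on $\cD$ and preserve $M$. Every basis of $M$ is independent of $\cD$ by (D4). So Lemma~\ref{L:ext} shows that $\cG$ is transitive on ordered bases of $M$.

Each $g\in\cG$ induces a collineation fixing every point of the line through $[p]$ and $[q]$. Let $\pi(g)$ be the restriction to $E$ of the linear map that induces this collineation and is the identity on the span of $[p]$ and $[q]$. Then $\pi\colon\cG\to GL(E)$ is a homomorphism. Put $G=\pi(\cG)$.

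Fix a vector $e_1$ spanning $[x_1]$, and define
\[
R=Ge_1,\qquad S=\{s\in D^\times:e_1s\in R\}.
\]
The set $S$ is a subgroup of $D^\times$. Every vector of $R$ spans a point $[u]$ with $u\in M$. By transitivity, each such point contains a vector $v\in R$, and the vectors of $R$ in it are exactly those of $vS$. Choose $e_i\in R$ spanning $[x_i]$ for $2\le i\le m$.

\begin{lemma}\label{L:glue}
Suppose that $g\in\cG$ and $\pi(g)e_1=e_1s$. Then there is $g'\in\cG$ with $g'x_1=gx_1$, with $g'x_i=x_i$ for $i\ge2$, and with $\pi(g')=\diag(s,1,\dots,1)$. Moreover, $G$ contains every element of $GL(E)$ that sends all the $e_i$ into $R$.
\end{lemma}

\begin{proof}
Put $\cA_1=\overline{\sigma(p,q,b,x_1)}$ and $\cA_2=\overline{\sigma(p,q,b,x_2,\dots,x_m)}$. Since $gx_1\in Cx_1$, the automorphism $g$ preserves $\cA_1$. By Lemma~\ref{L:indep}, there is an automorphism of $\cA_1\vee\cA_2$ that equals $g$ on $\cA_1$ and the identity on $\cA_2$. Extend it to $g'\in\cG$ by Lemma~\ref{L:ext}. The collineation of $g'$ agrees with that of $g$ on the span of $[x_1],[p],[q]$. It is the identity on the span of $[x_2],\dots,[x_m],[p],[q]$. The normalization of $\pi$ now gives the stated matrix.

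Conjugating by elements of $\cG$ that permute the $x_i$, we see that $G$ contains all diagonal matrices with entries in $S$. Let $v_1,\dots,v_m\in R$ be a basis of $E$. By transitivity on bases of $M$, some element of $G$ sends each $e_i$ into $v_iS$. Composing it with a diagonal matrix gives the map $e_i\mapsto v_i$.
\end{proof}
\end{paragr}

\begin{paragr}\textbf{Scalars and the Centralizer.}
Let $\Delta$ be the set of pairs $(s,c)\in S\times C$ for which some $g\in\cG$ satisfies
\[
\pi(g)e_1=e_1s,\qquad gx_1=cx_1 .
\]
It is a group under the law $(s,c)(s',c')=(ss',c'c)$, and it projects onto both $S$ and $C$. Hence $H=\{c:(1,c)\in\Delta\}$ is a normal subgroup of $C$.

\begin{lemma}\label{L:H}
The group $H$ lies in a compact normal subgroup $L_0$ of $C$ for which $Y=X/L_0$ is nontrivial.
\end{lemma}

\begin{proof}
The pair $(x_1,z)$ is not independent of $(x_2,\dots,x_m)$. So there is a bounded function $\psi$ of $x_2,\dots,x_m$, with mean zero, such that
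\[
k(x_1,z)=\E[\psi\mid x_1,z]\ne0 .
\]
Proper subfamilies of $x_1,\dots,x_m,z$ are independent. Thus $k$ is the kernel of a nonzero Hilbert--Schmidt operator $N$ on the space $L^2_0(X)$ of functions of mean zero.

Let $c\in H$. Lemma~\ref{L:glue} gives $g$ with $gx_1=cx_1$, with $gx_i=x_i$ for $i\ge2$, and with $\pi(g)=I$. Then $gz=c'z$ for some $c'\in C$. Hence $k\circ(c\times c')=k$, and $c$ commutes with $NN^*$.

It follows that $H$ preserves a nonzero finite-dimensional subspace of $L^2_0(X)$. Let $f=(f_1,\dots,f_d)$ be an orthonormal basis of this subspace. The functions
\[
\Phi_\gamma=\sum_{i=1}^d(f_i\circ\gamma)\overline{f_i},\qquad\gamma\in\Gamma,
\]
are $H$-invariant. Suppose that all of them were constant. The Gram matrix of the vectors $f\circ\gamma\in L^2_0(X)^d$ would then equal that of the vectors $f(\gamma\omega)\in\mathbb C^d$, for almost every $\omega\in X$. So the $f\circ\gamma$ would span a finite-dimensional space, contradicting weak mixing.

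Therefore the $H$-invariant sets form a nontrivial factor. It is preserved by $C$, because $H$ is normal. By Veech's theorem, its pointwise stabilizer $L_0$ has the required properties.
\end{proof}

Sending $s$ to $cL_0$ whenever $(s,c)\in\Delta$ defines a surjective antihomomorphism $\theta\colon S\to C/L_0$. We obtain a right action $ys=\theta(s)y$ of $S$ on $Y$. Let $\Lambda_0\subset S$ be the preimage of the image of $\Gamma$. It acts on $Y$ by the same transformations as $\Gamma$, so it is weakly mixing there. In particular, $\Lambda_0$ and $S$ are infinite. As a $\Lambda_0$-system, $Y$ is $2$-simple with countable centralizer $C/L_0=\theta(S)$.
\end{paragr}

\begin{paragr}\textbf{Addition of Scalars.}
So far $S$ is only a multiplicative group.

\begin{proposition}\label{P:add}
The set $K=S\cup\{0\}$ is a division subring of $D$, and $e_2+e_1t\in R$ for all $t\in K$.
\end{proposition}

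\begin{proof}
Let $T=\{t\in D:e_1+e_2t\in R\}$. By Lemma~\ref{L:glue}, $t\in T$ exactly when $G$ contains the map that sends $e_1$ to $e_1+e_2t$ and fixes the other $e_i$. So $T$ is an additive group. The diagonal matrices in $G$ show that $ST\subset T$. The permutation matrices in $G$ show that $t\in T$ exactly when $e_1t+e_2\in R$.

For $v=\sum_ie_i\alpha_i\in R$ with $\alpha_1\ne0$, let $h_v\in G$ send $e_1$ to $v$ and fix the other $e_i$. For $s\in S$,
\[
h_v^{-1}\diag(1,s,1,\dots,1)\,v=h_v^{-1}\big(v+e_2(s-1)\alpha_2\big)=e_1+e_2(s-1)\alpha_2 .
\]
Therefore
\begin{equation}\label{E:T}
(s-1)\alpha_2\in T .
\end{equation}
A vector of $R$ spanning $[z]$ has no zero coordinate. Applying \eqref{E:T} to it, with $s\ne1$, gives a nonzero $\tau\in T$.

Let $t\in T$ be nonzero, and put $v=e_1\tau+e_2$ and $v'=e_1t+e_2$. Then
\[
h_{v'}h_v^{-1}e_1=h_{v'}\big((e_1-e_2)\tau^{-1}\big)=e_1t\tau^{-1},
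\]
so $t\tau^{-1}\in S$. Hence $T=K\tau$. Thus $K$ is an additive group, and so it is a division ring. Finally, \eqref{E:T} applied to $e_1\tau+e_2$ gives $s-1\in T$. So $K\tau$ contains a nonzero element of $K$, and $T=K$.
\end{proof}

Copies in $M$ whose points are spanned by $e_1$, $e_2$ and $e_2+e_1$ are pairwise independent but not independent. Thus $X$ is not $3$-simple.
\end{paragr}

\begin{paragr}\textbf{A Joining with the Dual.}
For $v\in R$, choose $g\in\cG$ with $\pi(g)e_1=v$, and let $y_v$ be the image in $Y$ of the copy $gx_1$. Since $H\subset L_0$, this does not depend on the choice of $g$. We have
\[
y_{vs}=y_vs\quad(s\in K^\times),\qquad gy_v=y_{\pi(g)v}\quad(g\in\cG).
\]
In particular, the joint law of $(y_v)_{v\in R}$ is $G$-invariant.

\begin{proposition}\label{P:join}
There is a $K^\times$-invariant joining of $Y$ and $\hK$ other than the product measure.
\end{proposition}

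\begin{proof}
The variables $y_{e_1},y_{e_2},y_{e_2+e_1}$ are pairwise independent. By Lemma~\ref{L:dich}, the copies above the first two are measurable with respect to $\overline{\sigma(y_{e_1},y_{e_2})}$. Hence so is the copy above the third. By (D4), the three variables are not independent. By polarization there is therefore a unit vector $f\in L^2_0(Y)$ such that the functions $r_t$ on $Y$ defined by
\[
r_t(y_{e_1})=\E\big[f(y_{e_2+e_1t})\overline{f(y_{e_2})}\bigm| y_{e_1}\big],\qquad t\in K,
\]
satisfy $r_1\ne0$. Pairwise independence gives $r_0=1$, and $\int r_t=0$ for $t\ne0$.

For $t'\in K$, the map that sends $e_2$ to $e_2+e_1t'$ and fixes the other $e_i$ lies in $G$. Hence
\[
\E\big[f(y_{e_2+e_1t})\overline{f(y_{e_2+e_1t'})}\bigm| y_{e_1}\big]=r_{t-t'}(y_{e_1}).
\]
So $t\mapsto r_t(y)$ is positive definite on $K$ for almost every $y$. By Bochner's theorem there are probability measures $\eta_y$ on $\hK$, measurable in $y$, with $r_t(y)=\int\chi_t\,d\eta_y$. Their average is Haar measure.

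Invariance under $\diag(s,1,\dots,1)$ gives $r_t(ys)=r_{st}(y)$. That is, $\eta_{ys}$ is the image of $\eta_y$ under $\xi\mapsto\xi s$. Thus $\int\delta_y\times\eta_y\,dy$ is a joining. It is not the product, because $r_1\ne0$.
\end{proof}
\end{paragr}

\begin{paragr}\textbf{The Structure Theorem.}
It remains to show that $K$ is commutative and to turn the joining into a common factor.

\begin{theorem}\label{T:main}
Let $\Gamma$ be a countable abelian group, and let $X$ be a weakly mixing $\Gamma$-system that is $2$-simple but not simple. Then $X$ is not $3$-simple, and there exist a countably infinite field $K$, a finite subgroup $F\subset K^\times$ and a compact normal subgroup $L\subset C(X)$ with the following properties.
\begin{itemize}
\item[(i)] There is an isomorphism of probability spaces $X/L\to\hK/F$ that carries the action of $C(X)/L$ onto the action of $K^\times/F$.
\item[(ii)] The preimage $\Lambda\subset K^\times$ of the image of $\Gamma$ in $K^\times/F$ generates $K$ as a ring.
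\end{itemize}
\end{theorem}

\begin{proof}
We have seen that $X$ is not $3$-simple. Let $\eta$ be a $K^\times$-ergodic component, other than the product, of the joining in Proposition~\ref{P:join}. Write $(y,\xi)$ for its coordinates. By Proposition~\ref{P:field}, Lemma~\ref{L:dich} applies to the $K^\times$-system $\hK$. So $\xi$ takes finitely many values given $y$. The kernel of $\theta$ permutes these values and acts freely on $\hK\setminus\{0\}$. Hence $\ker\theta$ is finite.

\smallskip\noindent\emph{Step 1: $\Lambda_0$ generates $K$ as an additive group.}
Both $Y$ and $\hK$ are weakly mixing under $\Lambda_0$. So almost every $\Lambda_0$-ergodic component $\eta_0$ of $\eta$ is a joining of them, in which $\xi$ takes finitely many values given $y$. Fix such a component. It is not the product, so by Lemma~\ref{L:dich} applied to $Y$, the variable $y$ also takes finitely many values given $\xi$.

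Let $K_0$ be the additive group generated by $\Lambda_0$, and suppose that $K_0\ne K$. Its annihilator $K_0^\perp\subset\hK$ is a nonzero $\Lambda_0$-invariant compact subgroup. It has measure zero in $\hK$, since $K_0$ is infinite. Choose a $\Lambda_0$-ergodic component $\kappa\ne\delta_0$ of the Haar measure of $K_0^\perp$. It has no atoms, because all nonzero orbits are infinite.

Let $\zeta$ have law $\kappa$ and be independent of the Haar distributed variable $\xi$, and put $\xi'=\xi+\zeta$. By weak mixing, $(\xi,\xi')$ is a $\Lambda_0$-ergodic self-joining of $\hK$. Amalgamating twice, extend it to an ergodic joining $(y,\xi,\xi',y')$ in which $(y,\xi)$ and $(y',\xi')$ both have law $\eta_0$. Since $Y$ is $2$-simple, there are two cases.

If $y'$ is a function of $y$, then $\xi'$ takes finitely many values given $\xi$. This is impossible, as $\kappa$ has no atoms. If $y'$ is independent of $y$, then by (D4) it is independent of $(y,\xi)$. Applying (D4) again, $\xi$ is independent of $(y',\xi')$. This too is impossible, as $\xi'-\xi\in K_0^\perp$. Hence $K_0=K$.

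\smallskip\noindent\emph{Step 2: $K$ is a field.}
Let $\lambda\in\Lambda_0$. Since $\theta(\lambda)$ is central and $\ker\theta$ is finite, $\lambda$ has finitely many conjugates. Its centralizer is thus a division subring $K'$ whose multiplicative group has finite index in $K^\times$. In particular $K'$ is infinite. If there were $a\in K\setminus K'$, the elements $a+t$, for $t\in K'$, would lie in distinct cosets of $K'^\times$. Indeed, $a+t=(a+t')u$ with $t',u\in K'$ gives $a(1-u)\in K'$, so $u=1$ and $t=t'$. Hence $K'=K$. Thus $\Lambda_0$ is central, and $K$ is commutative by Step 1.

\smallskip\noindent\emph{Step 3: the common factor.}
The group $C/L_0=\theta(K^\times)$ is now known to be abelian. So every $\Gamma$-ergodic self-joining of $Y$ is $K^\times$-invariant, and $Y$ has minimal self-joinings of order two as a $K^\times$-system. By Lemma~\ref{L:dich}, under $\eta$ the conditional law of $y$ given $\xi$ has a finite support $A(\xi)$.

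Let $y$ and $y'$ be conditionally independent samples given $\xi$. Then $y'$ takes finitely many values given $y$. So their joint law has no product component, and $y'\in(C/L_0)y$ almost surely. By ergodicity, $C/L_0$ acts freely on $Y$ modulo null sets. Therefore $A(\xi)=Qy$ for a uniquely determined finite set $Q=Q(y,\xi)\subset C/L_0$. This set is a $K^\times$-invariant function of $(y,\xi)$, so it is constant. Each point of $A(\xi)$ is an atom, so $Qc=Q$ for all $c\in Q$. Hence $Q$ is a subgroup.

The map $\xi\mapsto A(\xi)$ is thus a $K^\times$-equivariant factor map from $\hK$ onto the nontrivial system $Y/Q$. By Veech's theorem and Proposition~\ref{P:field}, this factor is $\hK/F$, where $F\subset K^\times$ is a countable compact group and hence finite. Let $L$ be the preimage of $Q$ in $C$. Then $X/L=Y/Q$, which gives (i). Since $\Lambda\supset\Lambda_0$, Step 1 gives (ii).
\end{proof}
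\end{paragr}

\section{Groups with and without Counterexamples}

\begin{paragr}\textbf{Finitely Generated Groups.}
We use the standard consequence of the Nullstellensatz that a field which is finitely generated as a ring is finite.

\begin{theorem}\label{T:fg}
Every weakly mixing $2$-simple action of a finitely generated abelian group is simple. In particular, a weakly mixing $\Z^d$-action with minimal self-joinings of order two has minimal self-joinings of all orders, and a mixing $2$-simple $\Z^d$-action is mixing of all orders.
\end{theorem}

\begin{proof}
If the action is not simple, apply Theorem~\ref{T:main}. The group $\Lambda/F$ is a quotient of $\Gamma$, so $\Lambda$ is finitely generated. By (ii), the infinite field $K$ is then a finitely generated ring, a contradiction. The last assertion follows from the remark on mixing in Section~\ref{S:prelim}.
\end{proof}

The first assertion also holds for countable abelian groups of bounded exponent. In that case $\Lambda$ is a subgroup of $K^\times$ of bounded exponent, so it is finite.
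\end{paragr}

\begin{paragr}\textbf{The Exceptional Groups.}
For minimal self-joinings, the necessary condition on the group is also sufficient.

\begin{theorem}\label{T:groups}
A countable abelian group $\Gamma$ has a weakly mixing action with minimal self-joinings of order two, but not of all orders, if and only if some quotient of $\Gamma$ is isomorphic to $K^\times/F$, where $K$ is a countably infinite field and $F$ is finite. Every such action is a finite group extension of an action $\hK/F$ of this form.
\end{theorem}

\begin{proof}
For such an action, $C(X)$ is the image of $\Gamma$, so it is countable. The compact group $L$ of Theorem~\ref{T:main} is then finite, and (i) gives the necessity and the last statement. The sufficiency is Proposition~\ref{P:field}.
\end{proof}

For example, the free abelian group of countably infinite rank is $\mathbb Q^\times/\{\pm1\}$, and its free action on $\widehat{\mathbb Q}/\{\pm1\}$ is of this kind. So finite generation cannot be dropped from Theorem~\ref{T:fg}, even for torsion-free groups.
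\end{paragr}

\section{Rank One Actions of Torsion Groups}

\begin{paragr}\textbf{Towers over Finite Subgroups.}
Let the infinite abelian group $\Gamma$ be the union of an increasing sequence of finite subgroups $\Gamma_n$. An action has \textbf{rank one along $(\Gamma_n)$} when there are sets $B_n$ such that the levels $\gamma B_n$, $\gamma\in\Gamma_n$, are disjoint, and every measurable set is a limit in measure of unions of levels of the $n$th tower.

\begin{lemma}\label{L:rank}
A mixing action of rank one along $(\Gamma_n)$ has minimal self-joinings of order two.
\end{lemma}

\begin{proof}
We use the usual approximation by graph joinings. Let $\mu_\gamma$ be the joining carried by the graph of $\gamma$, and let $\nu$ be an ergodic self-joining. Put $a_{n,\gamma}=\nu(B_n\times\gamma B_n)/\mu(B_n)$. If $A$ and $A'$ are unions of levels of the $n$th tower, then invariance under $\Gamma_n$ gives
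\[
\nu(A\times A')=\sum_{\gamma\in\Gamma_n}a_{n,\gamma}\,\mu_\gamma(A\times A').
\]
Taking both sets to be the whole tower shows that $\sum_\gamma a_{n,\gamma}\to1$. So $\nu$ lies in the closed convex hull of $\{\mu_\gamma:\gamma\in\Gamma\}\cup\{\mu\times\mu\}$. This set is compact, by mixing. Since $\nu$ is an extreme point, it belongs to the set, by Milman's theorem.
\end{proof}
\end{paragr}

\begin{paragr}\textbf{Multiple Mixing.}
We can now describe how Kalikow's theorem extends to these actions.

\begin{theorem}\label{T:rank}
Let $X$ be a mixing action of rank one along finite subgroups of an infinite torsion abelian group. Exactly one of the following holds.
\begin{itemize}
\item[(a)] $X$ has minimal self-joinings of all orders and is mixing of all orders.
\item[(b)] $X$ is not mixing of order three, and it is a finite group extension of $\hK/F$, where $K$ is an infinite algebraic extension of a finite field and $F\subset K^\times$ is finite.
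\end{itemize}
For every such field, the $K^\times$-action on $\hK$ is a mixing rank one action of type (b).
\end{theorem}

\begin{proof}
Suppose that (a) fails. By Lemma~\ref{L:rank} and Theorem~\ref{T:groups}, $X$ is a finite group extension of some $\hK/F$, and $\Gamma$ maps onto $K^\times/F$. Then $K^\times$ is a torsion group, so $K$ is algebraic over a finite field. By Proposition~\ref{P:field}, the factor $\hK/F$ is not mixing of order three, so neither is $X$.

Conversely, write $K$ as an increasing union of finite fields $K_n$. Fix a nonzero homomorphism $\psi_n\colon K_n\to\mathbb R/\Z$, and put
\[
B_n=\{\xi\in\hK:\xi|_{K_n}=\psi_n\}.
\]
The group $K_n^\times$ acts freely and transitively on the nonzero homomorphisms. So the translates of $B_n$ under $K_n^\times$ are all the atoms, except one of measure $1/|K_n|$, of the partition determined by $\xi|_{K_n}$. These partitions increase to the full $\sigma$-algebra. Hence the action has rank one along $(K_n^\times)$, and Proposition~\ref{P:field} gives the rest.
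\end{proof}

Finally, let $K$ be the union of the fields $\mathbb F_{2^n}$ with $n$ squarefree. For each prime $\ell$, the $\ell$-adic valuation of $2^n-1$ is bounded over squarefree $n$. So $K^\times$ is a direct sum of finite cyclic groups, and Kalikow's theorem fails for this group.
\end{paragr}

\end{document}
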